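# Uniform and sharp exponential mixing of the Teichmüller flow on affine invariant manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Teichmüller flow on an affine invariant manifold is exponentially mixing. We strengthen this in two ways. First, the flow mixes at a uniform exponential rate on all flat unitary bundles whose holonomy has a given spectral gap. This yields a Selberg-type theorem for congruence covers of every affine invariant manifold. Second, in rank at least two, the foliated Laplacian has infinitely many eigenvalues in $(0,1/4)$. So the Avila–Gouëzel theorem is sharp, and Yoccoz's analogue of Selberg's conjecture fails for every stratum of abelian differentials of genus at least two.

## 1. Introduction

### Setting

Let $G=\mathrm{SL}(2,\mathbb R)$, $K=\mathrm{SO}(2)=\{k_\theta\}$ and $g_t=\mathrm{diag}(e^t,e^{-t})$. Let $\mu$ be an ergodic $G$-invariant probability measure on a stratum of area-one abelian differentials on a surface $S$ with singular set $\Sigma$. Quadratic differentials are treated through their orientation double covers, as in [AG, H].

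By [EM, EMM], the support $M$ of $\mu$ is an affine invariant manifold. It is properly immersed, and we pass to its normalization if it has self-intersections. The cone $\widehat M$ over $M$ has local period coordinates $(x,y)\in V\times V$, the real and imaginary parts of the differential. Here $V\subset H^1(S,\Sigma;\mathbb R)$ is a subspace of dimension $d$. The area is $A=[x,y]$, where $[\ ,\ ]$ is the intersection form, and $A^{d-1}dA\,d\mu$ is a Lebesgue measure in these coordinates.

The image $p(V)$ of $V$ in absolute cohomology is symplectic [AEM]. The *rank* of $M$ is $\frac12\dim p(V)$. A component of a stratum has rank equal to the genus.

Let $\Delta$ be the Laplacian along the $G$-orbits, for curvature $-1$, acting on the $K$-invariant functions in $L^2(M)$. Put
$$\Lambda(u)=(1-u^2)/4 .$$

Write $M=\Gamma\backslash\widetilde M$, where $\widetilde M$ is a component of the lift of $M$ to the Teichmüller space of the stratum and $\Gamma$ is its stabilizer in the mapping class group. Let $\rho$ be a unitary representation of $\Gamma$ on a separable Hilbert space $\mathcal H$. Denote by $L^2(\rho)$ the space of $\Gamma$-equivariant maps $s:\widetilde M\to\mathcal H$ with $\|s\|^2=\int_M|s|^2d\mu<\infty$. Let $\bar s$ be the integral over $M$ of the projection of $s$ to the fixed space $\mathcal H^\Gamma$. Put $\|s\|_*=\|s\|+\|\partial_\theta s\|$.

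### Previous results

- Exponential mixing was proved for strata by Avila–Gouëzel–Yoccoz [AGY] and Avila–Resende [AR], and for every $M$ by Avila–Gouëzel [AG]. Hamenstädt [H] gave a proof by symbolic coding.
- The strongest general result is that of [AG]: the spectrum of $\Delta$ in $[0,1/4)$ is discrete. That paper leaves open whether eigenvalues can accumulate at $1/4$, and whether Masur–Veech measures have any eigenvalue in $(0,1/4)$. Such eigenvalues were known on certain Teichmüller curves [AG, MW].
- Magee [Mag] proved a uniform mixing rate on the congruence covers of a *component of a stratum*, for levels coprime to a fixed integer. Yoccoz conjectured that these covers have no spectrum in $(0,1/4)$; see [Mag, §1].

### New results

**Theorem A.** *Let $\mathcal S\subset\Gamma$ be finite and let $\varepsilon>0$. There are $L,\beta>0$, depending only on $M,\mathcal S,\varepsilon$, with the following property. If a unitary representation $\rho$ satisfies*
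$$\sum_{\gamma\in\mathcal S}|\rho(\gamma)w-w|^2\ge\varepsilon|w|^2\qquad\text{for all }w\perp\mathcal H^\Gamma,\tag{1}$$
*then for all $s_1,s_2\in L^2(\rho)$ and $t\ge0$,*
$$\big|\langle s_1\circ g_t,s_2\rangle-\langle\bar s_1,\bar s_2\rangle\big|\le Le^{-\beta t}\|s_1\|_*\|s_2\|_* .$$

Hölder observables are covered, with a smaller uniform rate, by smoothing along $K$. The trivial representation gives the main theorem of [H].

Let $\Gamma(N)$ be the kernel of the action of $\Gamma$ on $H^1(S;\mathbb Z/N)$.

**Corollary A′.** *For every affine invariant manifold $M$ there is an integer $N_1$ such that the flow mixes exponentially on the covers $\Gamma(N)\backslash\widetilde M$, with $N$ square-free and coprime to $N_1$, with constants independent of $N$.*

**Theorem B.** *Let $M$ have rank at least two, and let $\chi$ be the second Lyapunov exponent of the Kontsevich–Zorich cocycle on $p(V)$. There are positive numbers*
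$$1=u_0>u_2>u_4>\cdots,\qquad u_k\to0,\qquad u_k\ge1-k(1-\chi),$$
*such that each $\Lambda(u_k)$ is an eigenvalue of $\Delta$. In particular, $\Delta$ has infinitely many eigenvalues in $(0,1/4)$, and they accumulate at $1/4$.*

The number $u_k$ is the abscissa of convergence of an explicit integral over pairs of cylinders, given in (8).

Put $\mathrm{Cov}_f(t)=\langle f\circ g_t,f\rangle-|\int f\,d\mu|^2$. Let $\beta(M)$ be the supremum of all $\beta$ such that $\mathrm{Cov}_f(t)=O(e^{-\beta t})$ for every $f\in C_c^\infty(M)$.

**Corollary B′.**

1. *Yoccoz's conjecture is false for every component of every stratum of abelian differentials of genus at least two, at every level.*
2. *In rank at least two, each exponential $e^{-(1-u_k)t}$, $k=2,4,\dots$, occurs in the asymptotic expansion of $\mathrm{Cov}_f$ for some $f\in C_c^\infty(M)$. Moreover, $\beta(M)<1$ and $\beta(M)\le2(1-\chi)$.*
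3. *For the hyperelliptic components, $\beta(M)\to0$ as the genus tends to infinity.*

Both theorems use the result of [AG] as an input. The constants in Theorem A are not effective.

## 2. Quoted results

**(F1)** [AG, Main Theorem]. For every $\delta>0$, the spectrum of $\Delta$ in $[0,1/4-\delta]$ consists of finitely many eigenvalues of finite multiplicity. Consequently $G$ has no almost invariant vectors in the space $L^2_0(M)$ of mean-zero functions, and $g_t$ is mixing.

**(F2)** [Fo; AG, §§4–5]. The tangent bundle of $\widetilde M$ is the direct sum of the flow direction and the invariant bundles
$$E^s=\{(0,w):[x,w]=0\},\qquad E^u=\{(w,0):[w,y]=0\}.$$
For a continuous $\Gamma$-invariant norm, $\|Dg_t|_{E^s}\|$ and $\|Dg_{-t}|_{E^u}\|$ are at most $1$ for $t\ge0$. Both tend to $0$ almost everywhere as $t\to\infty$. The Kontsevich–Zorich exponents $\pm1$ are simple, with Oseledets lines spanned by $p(x)$ and $p(y)$.

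**(F3)** [Ra, CHH]. If a unitary representation $\pi$ of $G$ has no almost invariant vectors, there are $L,\beta>0$ with $|\langle\pi(g_t)v,w\rangle|\le Le^{-\beta|t|}\|v\|_*\|w\|_*$ for all $v,w,t$.

**(F4)** Every translation surface contains a cylinder [Mas]. For each $R$, the number of cylinders of circumference at most $R$ is $\mu$-integrable [Ve, EMa]. Cylinders are always maximal and open.

**(F5)** [Wr, Theorem 1.1 and §2]. Suppose a surface in $\widehat M$ is not a self-intersection point. List all its horizontal cylinders, with heights $h_j$ and consistently oriented core curves $\gamma_j$. Let $I_j\in H^1(S,\Sigma;\mathbb R)$ be intersection with $\gamma_j$. Then $\sum h_jI_j\in V$.

## 3. Proof of Theorem A

The following proposition is an analogue of the Brooks–Burger transfer principle. Since $\Delta$ is not elliptic, we must exclude oscillation transverse to the $G$-orbits. We do so with the defect measures of Gérard [Ge] and Tartar. See [DD] for a related use of cotangent dynamics.

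**Proposition 1.** *If $\rho$ has no almost invariant vectors, then neither has the representation of $G$ on $L^2(\rho)$.*

*Proof.* Suppose that $s_n\in L^2(\rho)$ are almost invariant unit vectors. The functions $|s_n|$ are then almost invariant in $L^2(M)$. By (F1),
$$|s_n|\to1\quad\text{in }L^2(M).\tag{2}$$

**Step 1: a weak limit.** For compactly supported $\phi\in L^2(\widetilde M)$, put $s_n(\phi)=\int_{\widetilde M}\phi s_n\,d\mu\in\mathcal H$. Pass to a subsequence along which
$$(\phi,\phi')_\infty=\lim_n\langle s_n(\phi),s_n(\phi')\rangle$$
exists for all such $\phi,\phi'$. Let $\mathcal H_\infty$ be the Hilbert space defined by this semidefinite form. By (2), the class of $\phi$ has norm at most $\|\phi\|_{L^1}$.

Hilbert spaces have the Radon–Nikodym property. Hence there is a bounded measurable map $s_\infty:\widetilde M\to\mathcal H_\infty$, unique almost everywhere, such that the class of $\phi$ is $\int\phi s_\infty d\mu$.

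Since $s_n(\phi\circ\gamma^{-1})=\rho(\gamma)s_n(\phi)$, the group $\Gamma$ acts on $\mathcal H_\infty$ by a unitary representation $\rho_\infty$, and $s_\infty\in L^2(\rho_\infty)$. By almost invariance, $\phi$ and $\phi\circ g^{-1}$ have the same class for $g\in G$. So $s_\infty$ is $G$-invariant.

**Step 2: $s_\infty$ is constant.** This is Hopf's argument. Let $\Pi$ be the projection onto the flow-invariant vectors of $L^2(\rho_\infty)$. Let $f\in L^2(\rho_\infty)$ be smooth and compactly supported modulo $\Gamma$. Let $X$ be a smooth compactly supported vector field on $\widetilde M$ tangent to $E^s$.

By (F2), $X(f\circ g_t)\to0$ boundedly and almost everywhere. The mean ergodic theorem then gives $X\Pi f=0$ as a distribution. Such $f$ are dense, so $Xs_\infty=0$. Reversing time gives the same conclusion for $E^u$. Thus $ds_\infty=0$, and $s_\infty$ is constant because $\widetilde M$ is connected.

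**Step 3: $s_\infty=0$.** Choose $\phi$ with $\int\phi\,d\mu=1$ and put $w_n=s_n(\phi)$. Then $|w_n|\to|s_\infty|$. For every $\gamma\in\Gamma$, Step 2 gives
$$|\rho(\gamma)w_n-w_n|\to\Big|\int(\phi\circ\gamma^{-1}-\phi)s_\infty\,d\mu\Big|=0 .$$
As $\rho$ has no almost invariant vectors, $s_\infty=0$. Therefore $|s_n(\phi)|\to0$ for every compactly supported $\phi\in L^2$.

**Step 4: a defect measure.** For a bounded operator $P$ on $L^2(\widetilde M)$ with compactly supported kernel, put
$$e(P)=\lim_n\int_{\widetilde M}\langle(P\otimes1)s_n,s_n\rangle\,d\mu,$$
with the limit taken along a fixed nonprincipal ultrafilter. Then $|e(P)|$ is at most $\|P\|$ times a constant depending on the support. By Step 3, $e$ vanishes on operators of finite rank, hence on compact operators.

For a classical pseudodifferential operator $P$ of order zero, $e(P)$ therefore depends only on the principal symbol $b\in C_c^\infty(S^*\widetilde M)$.

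This functional of $b$ is positive. Indeed, let $b\ge0$, and let $\phi$ be a real cutoff equal to $1$ on the projection of the support of $b$. For $\delta>0$, the symbol $b+\delta\phi^2$ is the square of the smooth symbol $\phi\sqrt{b+\delta}$, and $e(P^*P)\ge0$ for every $P$. Now let $\delta\to0$.

So $e$ is a Radon measure on the cosphere bundle $S^*\widetilde M$. By (2) it projects to $\mu$. Principal symbols transform naturally under diffeomorphisms. Hence $e$ is $\Gamma$-invariant because $\rho$ is unitary, and $G$-invariant because the $s_n$ are almost invariant. We obtain a $G$-invariant probability measure on $\Gamma\backslash S^*\widetilde M$ projecting to $\mu$.

**Step 5: no such measure exists.** Consider the covectors $\omega$ with $\omega|_{E^s}\neq0$. By (F2), the ratio $\|\omega|_{E^u}\|/\|\omega|_{E^s}\|$ tends to $0$ along almost every forward orbit. By Poincaré recurrence it vanishes almost everywhere. So almost every covector annihilates $E^s$ or $E^u$.

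By $K$-invariance and Fubini's theorem, there is $\omega\ne0$ such that $k_\theta\omega$ annihilates one of these bundles, say $E^s$, for a set of $\theta$ of positive measure. By analyticity in $\theta$, this holds for all $\theta$.

Since $k_{\pi/2}$ exchanges $E^s$ and $E^u$, the covector $\omega$ annihilates both. It also annihilates all $K$-conjugates of the generator of the stable horocycle flow. These span $\mathfrak{sl}_2(\mathbb R)$, so $\omega$ annihilates the flow direction. Hence $\omega=0$, a contradiction. ∎

*Proof of Theorem A.* On the summand $L^2(M)\otimes\mathcal H^\Gamma$, apply (F1) and (F3) in each coordinate and sum by Cauchy–Schwarz. We may therefore assume $\mathcal H^\Gamma=0$.

If no uniform constants exist, choose such a representation $\rho_n$ satisfying (1) for which $L=n$, $\beta=1/n$ fails. The direct sum of the $\rho_n$ satisfies (1) for all vectors, so it has no almost invariant vectors. Proposition 1 and (F3) give constants valid for all the $\rho_n$, a contradiction. ∎

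*Proof of Corollary A′.* By Filip [Fi], $\widehat M$ is quasi-projective. Hence the image of $\Gamma$ in $\mathrm{GL}(H^1(S;\mathbb Z))$ is finitely generated. By Deligne [De, 4.2.9], the identity component of its Zariski closure is semisimple, hence perfect.

For such a group, the Cayley graphs of the reductions modulo square-free $N$ coprime to a fixed integer form a family of expanders [SV, Theorem 1]. So the representations $\ell^2(\Gamma/\Gamma(N))$ satisfy (1) with fixed $\mathcal S$ and $\varepsilon$. For these representations, $L^2(\rho)=L^2(\Gamma(N)\backslash\widetilde M)$, and Theorem A applies. ∎

## 4. Pairs of cylinders

From now on $M$ has rank at least two, so $d\ge4$. Put $n=d-3$. Our test functions will be defined on $M$. We may compute their inner products on a finite manifold cover, so we ignore orbifold points.

The test functions are Siegel–Veech transforms [Ve] of cylinders, weighted by Jacobi polynomials in the area. The key geometric fact is that stretching one cylinder changes the area fraction of a transverse cylinder *affinely*. This makes different degrees orthogonal and even degrees positive.

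### Bands

A single cylinder cannot always be stretched inside $\widehat M$, so we use weighted families.

Choose a surface in $\widehat M$, off the self-intersection locus, on which any two integral classes with parallel nonzero holonomy are proportional as functionals on $V$. This excludes only a null set. By (F4) we may rotate it so that it has horizontal cylinders. Let $w_1,\dots,w_e$ be their heights, rescaled so that $w_1=1$. These weights are now fixed.

A *band* on a surface in $\widehat M$ is a tuple $C=(C_1,\dots,C_e)$ of distinct parallel cylinders, with consistently oriented core curves $\gamma_j$, such that

- the $\gamma_j$ are proportional as functionals on $V$, and
- $\sigma:=\sum w_jI_j\in V$, where $I_j(\delta)=\gamma_j\cdot\delta$.

Bands exist by (F5). They persist under small deformations in $\widehat M$ and under $\mathrm{GL}^+(2,\mathbb R)$. If $h_j$ is the height of $C_j$, put
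$$\alpha=\sum w_j\gamma_j,\quad v=(\alpha(x),\alpha(y)),\quad \ell=|v|,\quad h=\min_j\frac{h_j}{w_j},\quad a=\frac{h\ell}{A}\in(0,1].$$
The number $a$ is $\mathrm{GL}^+(2,\mathbb R)$-invariant. If $M$ is a component of a stratum, one may take $e=1$. Then $\ell,h,a$ are the circumference, height and area fraction of an oriented cylinder.

**Lemma 2.**

1. *There is $N_0$ such that a surface has at most $N_0$ bands parallel to a given line, and an area-one surface has at most $N_0$ bands with $h>1$.*
2. *There is $\kappa_0<\infty$ such that $\int_M\sum_C\ell^{-2}\phi(\log h)\,d\mu=\kappa_0\int_{\mathbb R}\phi$ for all Borel $\phi\ge0$.*
3. *Some surface has two non-parallel bands.*

*Proof.* (1) The number of disjoint cylinders is bounded by the topology, which gives the first assertion. If two distinct cylinders meet, the circumference of each is at least the height of the other. On an area-one surface, distinct cylinders of height greater than $1$ are therefore disjoint. Apply this to $C_1$.

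(2) The measure $\int_M\sum_C\delta_{(v,a)}d\mu$ on $(\mathbb R^2\setminus0)\times(0,1]$ is $G$-invariant. By (F4) and part (1), it is finite on $\{|v|\le R\}$. It is thus the product of Lebesgue measure in $v$ and a finite measure in $a$. Now use $h=a/|v|$ and polar coordinates.

(3) The surfaces having a band form a nonempty open invariant subset of $M$. If the bands on each surface were all parallel, their direction would push $\mu$ to a nonzero finite $G$-invariant measure on $\mathbb{RP}^1$. No such measure exists. ∎

### The measure on pairs

Let $Y$ be the space of triples $(q,C,C')$, where $q\in\widehat M$ and $C,C'$ are bands on $q$ with $\det(v,v')>0$. Primes refer to $C'$. The space $Y$ is nonempty and inherits period coordinates and Lebesgue measure. Define the $\mathrm{GL}^+(2,\mathbb R)$-invariant functions
$$c=\frac{\det(v,v')}{A},\quad \iota=\alpha\cdot\alpha',\quad \xi=\frac{a'}{c},\quad \eta=a\xi,\quad \tau=\frac{\xi(\iota-c)}{1-a}.$$
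The proof of Lemma 3 shows that $a<1$ almost everywhere.

Let $Z\subset Y$ be the slice $\{v=(1,0),\ v'=(0,1)\}$, with its induced Lebesgue measure $d\zeta$. Put
$$d\nu=c^{d-1}d\zeta .$$
We have $Y\cong\mathrm{GL}^+(2,\mathbb R)\times Z$. Complete $\alpha,\alpha'$ to a basis of $V^*$. Up to constants, Lebesgue measure on $Y$ is then
$$\det(v,v')^{d-2}\,dv\,dv'\,d\zeta=c^dA^{d-1}\,dA\,dg\,d\zeta,$$
where $dg$ is Haar measure on $G$. Write $\bar\zeta$ for $\zeta$ rescaled to area one. It follows that, for $f\ge0$,
$$\int_M\sum_{\det(v,v')>0}f(q,C,C')\,d\mu=\mathrm{const}\int_Z\int_Gf(g\bar\zeta)\,dg\;c\,d\nu(\zeta).\tag{3}$$

**Lemma 3.** *There are a nonzero $\sigma$-finite measure space $(\Omega,m)$ and a measurable map $\Omega\times(0,1)\to Z$ with the following properties.*

1. *The second coordinate corresponds to $a$, and the map pushes $m\otimes(1-a)^nda$ to $\nu$.*
2. *On each fibre $\{*\}\times(0,1)$, the functions $\xi$ and $\tau$ are constant, and $a'$ is an affine function of $a$ with slope $\tau$.*
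3. *$0<|\tau|\le1$ almost everywhere.*

For single cylinders in strata, the density $(1-a)^{d-3}$ goes back to Vorobets [Vo].

*Proof.* Let $Y_0\subset Y$ be the set where $v=(1,0)$ and $v'=(0,\ell')$. Vertical rescaling gives a projection $Y_0\to Z$ with fibre coordinate $\ell'>0$. On $Y_0$, the vector $y$ varies in the $(d-1)$-dimensional space $\ker\alpha$. The induced Lebesgue measure is therefore $dx\,dy=\ell'^{\,d-2}d\ell'\,d\zeta$. Since $A=\ell'/c$,
$$A^{1-d}\,dx\,dy=d\nu\;d\ell'/\ell'.$$

Put $B=A-h\ge0$. If $B=0$, the cylinders $C_j$ fill the surface and have heights $hw_j$. Then $y=h\sigma$, which happens only on a null set. Also, $B$ is proportional to $\ell'$ on each fibre of $Y_0\to Z$. Hence $\nu$ is the push-forward of
$$\mathbf 1_{\{0\le\log B\le1\}}\,A^{1-d}\,dx\,dy.\tag{4}$$

For $t>-h$, stretch each $C_j$ vertically to height $h_j+tw_j$, leaving the rest of the surface unchanged. In period coordinates this is the translation
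$$(x,y)\mapsto(x,y+t\sigma).$$
Since $\sigma\in V$ and $\widehat M$ is properly immersed, the whole path stays in $\widehat M$. The stretch preserves the vertical measured foliation, so $C'$ persists and $h'$ is unchanged. Thus it maps $Y_0$ to $Y_0$ where defined, and it preserves $dx\,dy$. It acts by
$$h\mapsto h+t,\qquad A\mapsto A+t,\qquad \ell'\mapsto\ell'+\iota t .$$

Consequently $Y_0\cong\{h=1\}\times(0,\infty)$, with second coordinate $h$. By translation invariance, $dx\,dy=dm_0\,dh$ for a Radon measure $m_0$. The quantities $B$, $h'$, $\iota$ and $\ell_0'=\ell'-\iota h$ do not depend on $h$.

Substituting $a=h/(B+h)$ gives
$$A^{1-d}dh=B^{2-d}(1-a)^{d-3}da .$$
By (4), part (1) holds with $\Omega=\{h=1,\ 0\le\log B\le1\}$ and $m=B^{2-d}m_0$.

Along a fibre, $\xi=h'$ is constant, and
$$a'=\frac{h'(\ell_0'+\iota h)}{B+h}=h'\Big(\frac{\ell_0'}{B}(1-a)+\iota a\Big).$$
This is affine in $a$, with slope $h'(\iota B-\ell'_0)/B=h'(\iota A-\ell')/B=\tau$. This proves part (2). Since $0<a'\le1$ for all $a\in(0,1)$, we also get $|\tau|\le1$.

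Finally, in a chart of $Y$,
$$A(\iota-c)=\iota[x,y]-\big(\alpha(x)\alpha'(y)-\alpha'(x)\alpha(y)\big).$$
The first bilinear form has rank $0$ or at least $4$, because $M$ has rank at least two. The second has rank exactly $2$. Their difference is a nonzero polynomial, so $\iota\ne c$ almost everywhere on $Y$. By invariance, the same holds on $Z$. ∎

## 5. A resolvent formula

For $u>1$, the resolvent $R_u=(\Delta-\Lambda(u))^{-1}$ is convolution along $G$-orbits with the hyperbolic Green's function. This kernel is positive and integrable, and at $g_t$ it is comparable to $e^{-(1+u)t}$ for $t\ge1$.

In the upper half-plane, put $h=\sqrt{\operatorname{Im}z}$. The formula for horocycle integrals of the Green's function [Iw, Ch. 5] gives
$$R_u\big[h\,\phi(\log h)\big]=\frac{2h}{u}\int_{\mathbb R} e^{-u|r-\log h|}\phi(r)\,dr.\tag{5}$$
Indeed, on such functions $\Delta-\Lambda(u)$ acts by $\phi\mapsto\frac14(u^2\phi-\phi'')$.

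For $\operatorname{Re}u>0$ and $b\in\mathbb R$, define
$$E_u(b)=\int_{\mathbb R}e^{-u|b+\log\cosh\theta|}\,d\theta .$$
The function $\log\cosh\theta$ is nonnegative, is $1$-Lipschitz, and lies between $|\theta|-\log2$ and $|\theta|$. This gives:

- **(E1)** $E_u(b)=e^{-ub}E_u(0)$ for $b\ge0$. For real $u$, $E_u(b)\le e^{-ub}E_u(0)$ for all $b$.
- **(E2)** $|E_u(b)|\le2^{2+\operatorname{Re}u}/\operatorname{Re}u$. For fixed $b$, $uE_u(b)\to2$ as $u\downarrow0$.
- **(E3)** $E_2(b)\ge1$ for $b\le0$.

**Lemma 4.** *Let $\Phi(r,a),\Phi'(r,a)\ge0$ be bounded Borel functions that vanish for large $|r|$. Put $f_C=\ell^{-1}\Phi(\log h,a)$ and $f'_{C'}=\ell'^{-1}\Phi'(\log h',a')$, viewed as functions along $G$-orbits. Let $W\ge0$ be a $G$-invariant Borel function of pairs of bands that does not depend on their orientations. Then, for $u>1$,*
$$\int_M\sum_{C\nparallel C'}W\,(R_uf_C)f'_{C'}\,d\mu=\frac{\kappa}{u}\int_ZW\iint E_u(r+r'-\log\eta)\,\Phi(r,a)\Phi'(r',a')\,dr\,dr'\,d\nu,$$
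*where $\kappa>0$ is a constant.*

*Proof.* Reversing the orientation of $C'$ reduces the sum, up to a factor $2$, to pairs with $\det(v,v')>0$. Apply (3).

At $g\bar\zeta$, the heights are $h=h_0/|ge_1|$ and $h'=h'_0/|ge_2|$, where $e_1,e_2$ is the standard basis and $h_0h_0'=\eta$. So we can identify $K\backslash G$ with the upper half-plane in such a way that
$$h'^2=\operatorname{Im}z,\qquad h^2=\eta^2\operatorname{Im}z/|z|^2 .$$
Write $z=e^{2r'}(\sinh\theta+i)$. Then $h'=e^{r'}$ and $hh'\cosh\theta=\eta$, and the area element is $2\cosh\theta\,d\theta\,dr'$. Since $\ell^{-1}=h/a$, formula (5) shows that the integral of $(R_uf_C)f'_{C'}$ over the half-plane is
$$\frac{4\eta}{u\,aa'}\iint E_u(r+r'-\log\eta)\,\Phi(r,a)\Phi'(r',a')\,dr\,dr'.$$
The factor $\eta/(aa')=1/c$ cancels the factor $c$ in (3). ∎

### Test functions

Define Jacobi polynomials by Rodrigues' formula:
$$P_k(u,a)=a^{-u}(1-a)^{-n}\,\partial_a^k\big[a^{u+k}(1-a)^{n+k}\big].$$
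This is a polynomial in $(u,a)$ of degree $k$ in each variable. Its leading coefficient in $a$ is $(-1)^k\prod_{i=1}^k(u+n+k+i)$.

Let $u\ge0$ and $j\le k$, and let $a'$ be an affine function of $a$ with slope $\tau$. Integrating by parts $k$ times produces no boundary terms and gives
$$\int_0^1a^u(1-a)^nP_k(u,a)P_j(u,a')\,da=\delta_{jk}\,Q_k(u)\,\tau^k,\tag{6}$$
where
$$Q_k(u)=k!\prod_{i=1}^k(u+n+k+i)\int_0^1a^{u+k}(1-a)^{n+k}da .$$
The function $Q_k$ is holomorphic for $\operatorname{Re}u>-1$ and positive for $u\ge0$.

Fix a nonzero $\psi\in C_c^\infty(0,\infty)$ with $\psi\ge0$, and put $\hat\psi(u)=\int\psi(r)e^{-ur}dr$. Define
$$\Phi_k(r,a)=P_k(\partial_r,a)\psi(r),\qquad F_k=\sum_C\ell^{-1}\Phi_k(\log h,a).$$
Then $\int\Phi_k(r,a)e^{-ur}dr=\hat\psi(u)P_k(u,a)$. The function $F_k$ is real and $K$-invariant, and its defining sum has at most $N_0$ nonzero terms. By Cauchy–Schwarz and Lemma 2(2),
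$$\|F_k\|^2\le\Big\|\sum_C\ell^{-1}|\Phi_k(\log h,a)|\Big\|^2\le L_k\sum_{i=0}^k\int|\psi^{(i)}|^2,\tag{7}$$
with $L_k$ independent of $\psi$.

For even $k$, define
$$D_k(u)=\int_{\{\xi<1\}}\xi^u\tau^k\,dm,\qquad u_k=\inf\{u\in\mathbb R:D_k(u)<\infty\}.\tag{8}$$
Thus $D_k$ is the Laplace transform of a positive measure, and it does not depend on $\psi$.

**Proposition 5.** *We have $m\{\xi\ge1\}<\infty$ and $u_k\le1$. For even $j\le k$ and $u>1$,*
$$\langle R_uF_k,F_j\rangle=H_{kj}(u)+\delta_{jk}\,\frac{\kappa}{u}E_u(0)\,\hat\psi(u)^2Q_k(u)D_k(u),\tag{9}$$
*where $H_{kj}$ is holomorphic on $\operatorname{Re}u>0$. Moreover,*
$$\lim_{u\downarrow0}u^2H_{kk}(u)=2\kappa\,\hat\psi(0)^2Q_k(0)\int_{\{\xi\ge1\}}\tau^k\,dm.\tag{10}$$

*Proof.* For $u>1$, the operator $R_u$ is bounded and has a positive kernel. By (7), the expansion of $\langle R_uF_k,F_j\rangle$ over pairs of bands converges absolutely. Lemma 4 with $W=1$ therefore applies by linearity. We split the pairs into three classes.

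*Non-parallel pairs with $\xi<1$.* Here $\eta=a\xi<1$ and $r,r'>0$. By (E1), their contribution is
$$\frac\kappa uE_u(0)\hat\psi(u)^2\int_{\{\xi<1\}}\xi^ua^uP_k(u,a)P_j(u,a')\,d\nu .$$
By Lemma 3 and (6), this is the last term of (9). Taking $j=k=0$ shows that $D_0(u)<\infty$ for $u>1$. Since $|\tau|\le1$, we get $u_k\le1$.

*Non-parallel pairs with $\xi\ge1$.* First take $j=k=0$ and $u=2$ in Lemma 4. By (E1) and (E3), the inner double integral is bounded below by a positive constant on $\{\eta\ge1/2\}$. So this set has finite $\nu$-measure. It contains $\{\xi\ge1,\ a\ge1/2\}$. By Lemma 3, both $m\{\xi\ge1\}$ and $\nu\{\xi\ge1\}$ are finite.

By (E2), the contribution of $\{\xi\ge1\}$ is therefore holomorphic on $\operatorname{Re}u>0$, for all $j,k$. For $j=k$, dominated convergence shows that $u^2$ times this contribution tends to
$$2\kappa\hat\psi(0)^2\int_{\{\xi\ge1\}}P_k(0,a)P_k(0,a')\,d\nu$$
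as $u\downarrow0$. By (6), this is the right side of (10).

*Parallel pairs, including $C=C'$.* By (5), their contribution is
$$\frac2u\int_M\sum_{C\parallel C'}\frac{\Phi_j(\log h',a')}{\ell\ell'}\int e^{-u|r-\log h|}\Phi_k(r,a)\,dr\,d\mu .$$
For positive bounded $\operatorname{Re}u$, the inner integral is $O(e^{-(\operatorname{Re}u)|\log h|})$. Each band is parallel to at most $N_0$ bands. By Cauchy–Schwarz and Lemma 2(2), the expression is at most a constant times
$$\frac1{|u|}\Big(\int_M\sum_C\ell^{-2}e^{-2(\operatorname{Re}u)|\log h|}\,d\mu\Big)^{1/2}=\frac{\kappa_0^{1/2}}{|u|(\operatorname{Re}u)^{1/2}} .$$
The domination is locally uniform, so this contribution is holomorphic on $\operatorname{Re}u>0$. It is $o(u^{-2})$ as $u\downarrow0$.

Let $H_{kj}$ be the sum of the last two contributions. ∎

## 6. Proof of Theorem B

All indices $j,k$ are even. Let $\varsigma_{kj}$ be the spectral measure of $\Delta$ for the pair $F_k,F_j$, so that
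$$\langle R_uF_k,F_j\rangle=\int\frac{d\varsigma_{kj}(\lambda)}{\lambda-\Lambda(u)} .$$
The map $\Lambda$ sends $\{\operatorname{Re}u>0\}$ biholomorphically onto $\mathbb C\setminus[1/4,\infty)$. Stieltjes inversion therefore gives:

**(S)** If $u_*\ge0$ and this function extends holomorphically to $\operatorname{Re}u>u_*$, then $\varsigma_{kj}$ vanishes on $[0,\Lambda(u_*))$.

**Step 1: $u_k>0$.** This is analogous to Beardon's theorem [Be] that a non-elementary Fuchsian group with a parabolic element has critical exponent greater than $1/2$.

Suppose $u_k\le0$. By (9) and (S), the positive measure $\varsigma_{kk}$ is supported in $[1/4,\infty)$, for every choice of $\psi$. Hence
$$u^2\int\frac{d\varsigma_{kk}(\lambda)}{\lambda-\Lambda(u)}\le4\|F_k\|^2\qquad(u>0).$$
By analytic continuation, the integral equals the right side of (9) for all $u>0$. Let $u\downarrow0$. Using (10), (E2), monotone convergence in (8), and (7), we obtain
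$$2\kappa\,Q_k(0)\Big(\int\psi\Big)^2\int_\Omega\tau^k\,dm\;\le\;4L_k\sum_{i=0}^k\int|\psi^{(i)}|^2 .$$
Replace $\psi(r)$ by $\psi(r/T)$ and let $T\to\infty$. The left side is multiplied by $T^2$, while the right side is $O(T)$. Therefore $\int\tau^kdm=0$. Since $k$ is even, this contradicts Lemma 3(3).

**Step 2: $\Lambda(u_k)$ is an eigenvalue.** By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence. So $D_k$ is singular at $u_k$. Its prefactor in (9) is holomorphic and positive there, and $H_{kk}$ is holomorphic there. Hence $\Lambda(u_k)$ lies in the support of $\varsigma_{kk}$.

Since $\Lambda(u_k)<1/4$, (F1) shows that it is an isolated point of the spectrum. It is therefore an eigenvalue, and the projection $\varphi_k$ of $F_k$ to its eigenspace is nonzero.

**Step 3: the $u_k$ decrease strictly to $0$.** For $j<k$, (9) and (S) show that $\varsigma_{kj}$ vanishes on $[0,1/4)$. So $\varphi_j\perp\varphi_k$, whether or not the two eigenvalues coincide. By (F1), $u_k\to0$.

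The function $F_0$ has positive mean, so $\varsigma_{00}$ has an atom at $0$. By (9) and (S), $u_0=1$.

Cauchy–Schwarz in (8) gives $2u_{k+2}\le u_k+u_{k+4}$. A positive convex sequence tending to $0$ is strictly decreasing.

**Step 4: bands span $p(V)$.** Let $\mathcal V(q)\subset p(V)$ be the span of the classes $p(\sigma)$ of all bands on $q$. Bands persist under small deformations. So the set where $\dim\mathcal V$ is maximal is open and $G$-invariant, and $\mathcal V$ is locally constant on it. By ergodicity this set has full measure.

Being an invariant subbundle, $\mathcal V$ is almost everywhere the sum of its intersections with the Oseledets spaces. By (F2), two of these spaces are the lines through $p(x)$ and $p(y)$. The others lie in the symplectic complement $V_0(q)$ of these two lines in $p(V)$.

Almost everywhere, a band has $\alpha(x)\neq0$ and $\alpha(y)\ne0$. Then $p(\sigma)$ has nonzero components on both lines, and so $p(x)\in\mathcal V$. Now $\mathcal V$ is locally constant, while $x$ ranges, up to scale, over an open subset of $V$. It follows that $\mathcal V=p(V)$ almost everywhere.

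**Step 5: $u_k\ge1-k(1-\chi)$.** Let $k\ge2$, and let $\sigma^0$ be the projection of $p(\sigma)$ to $V_0$. It is constant along $G$-orbits. On an area-one surface,
$$[\sigma^0,\sigma'^0]=\alpha\cdot\alpha'-\det(v,v').$$
Put $W=|[\sigma^0,\sigma'^0]|^k$. This vanishes for parallel pairs. On $Z$ it equals $|\iota-c|^k\le\tau^k\xi^{-k}$.

Let $\mathcal A(g,q)$ be the Kontsevich–Zorich cocycle on $V_0$, measured in the Hodge norm. Its top exponent is $\chi$.

By Step 4, there are a nonempty, open, relatively compact, $K$-invariant set $U\subset M$ and a number $T$ with the following property. For $q\in U$, the bands with $|\log h|\le T$ include a family whose classes $\sigma^0$ form a basis of $V_0(q)$, uniformly comparable to an orthonormal basis.

Take $\Phi=\Phi'=\mathbf 1_{\{|r|\le T\}}$ in Lemma 4. The intersection form on $V_0$ is nondegenerate, and $\ell^{-1}=h/a\ge e^{-T}$ for the bands in question. Hence, whenever $q$ and $gq$ both lie in $U$,
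$$\sum_{C\nparallel C'}W\,f_C(gq)f'_{C'}(q)\ge\mathrm{const}\cdot\|\mathcal A(g,q)\|^k .$$

Let $u>k+u_k$. By (E1), (E2) and $\eta\le\xi$, the right side of Lemma 4 is at most a constant times
$$\int_Z\tau^k\xi^{-k}\min(1,\xi^u)\,d\nu\le m\{\xi\ge1\}+D_k(u-k)<\infty .$$
On the left side, write the convolution in Cartan coordinates, where Haar measure has density $\sinh2t$. The lower bound for the Green's function gives
$$\int_1^\infty e^{(1-u)t}\int_{U\cap g_{-t}U}\|\mathcal A(g_t,q)\|^k\,d\mu\,dt<\infty .$$

By mixing, $\mu(U\cap g_{-t}U)\to\mu(U)^2>0$. Also $t^{-1}\log\|\mathcal A(g_t,q)\|\to\chi$ in measure. So for each $\delta>0$, the inner integral is at least a positive constant times $e^{k(\chi-\delta)t}$ for large $t$. It follows that $u\ge1+k\chi$. Letting $u\downarrow k+u_k$ completes the proof. ∎

*Proof of Corollary B′.* (1) A component of a stratum of genus at least two has rank at least two. Its eigenfunctions lift to every finite cover.

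(2) For $K$-invariant $f$, the correlation $\langle f\circ g_t,f\rangle$ is the integral of the spherical functions against the spectral measure of $f$. For $0<u<1$, the spherical function with eigenvalue $\Lambda(u)$ equals $\mathbf c(u)e^{-(1-u)t}+O(e^{-t})$, with $\mathbf c(u)>0$. It dominates in absolute value all spherical functions with larger eigenvalue.

Let $\Pi_u$ be the projection onto the eigenspace of $\Lambda(u)$. By (F1), for every $\delta\in(0,1)$,
$$\mathrm{Cov}_f(t)=\sum_{\delta<u<1}\mathbf c(u)\,\|\Pi_uf\|^2e^{-(1-u)t}+O(e^{-(1-\delta)t}),$$
and the sum is finite. By density, some $K$-invariant $f\in C_c^\infty(M)$ has $\Pi_{u_k}f\neq0$. Taking $k=2$ gives $\beta(M)\le1-u_2$, which is less than $1$ and at most $2(1-\chi)$.

(3) For the hyperelliptic components, $\chi\to1$ as the genus tends to infinity [EKMZ]. Apply part (2). ∎

## References

- [AEM] A. Avila, A. Eskin, M. Möller, *Symplectic and isometric SL(2,R)-invariant subbundles of the Hodge bundle*, J. reine angew. Math. 732 (2017).
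- [AG] A. Avila, S. Gouëzel, *Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichmüller flow*, Ann. of Math. 178 (2013).
- [AGY] A. Avila, S. Gouëzel, J.-C. Yoccoz, *Exponential mixing for the Teichmüller flow*, Publ. Math. IHÉS 104 (2006).
- [AR] A. Avila, M. J. Resende, *Exponential mixing for the Teichmüller flow in the space of quadratic differentials*, Comment. Math. Helv. 87 (2012).
- [Be] A. Beardon, *The exponent of convergence of Poincaré series*, Proc. London Math. Soc. 18 (1968).
- [CHH] M. Cowling, U. Haagerup, R. Howe, *Almost $L^2$ matrix coefficients*, J. reine angew. Math. 387 (1988).
- [DD] J. DeWitt, D. Dolgopyat, *Conservative coexpanding on average diffeomorphisms*, arXiv:2503.06855.
- [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [EKMZ] A. Eskin, M. Kontsevich, M. Möller, A. Zorich, *Lower bounds for Lyapunov exponents of flat bundles on curves*, Geom. Topol. 22 (2018).
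- [EM] A. Eskin, M. Mirzakhani, *Invariant and stationary measures for the SL(2,R) action on moduli space*, Publ. Math. IHÉS 127 (2018).
- [EMa] A. Eskin, H. Masur, *Asymptotic formulas on flat surfaces*, Ergodic Theory Dynam. Systems 21 (2001).
- [EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Isolation, equidistribution, and orbit closures for the SL(2,R) action on moduli space*, Ann. of Math. 182 (2015).
- [Fi] S. Filip, *Splitting mixed Hodge structures over affine invariant manifolds*, Ann. of Math. 183 (2016).
- [Fo] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).
- [Ge] P. Gérard, *Microlocal defect measures*, Comm. Partial Differential Equations 16 (1991).
- [H] U. Hamenstädt, *Exponential mixing of the Teichmüller flow on affine invariant manifolds*, arXiv preprint (2025).
- [Iw] H. Iwaniec, *Spectral Methods of Automorphic Forms*, 2nd ed., AMS, 2002.
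- [Mag] M. Magee, *On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials*, Compos. Math. 155 (2019); arXiv:1609.05500.
- [Mas] H. Masur, *Closed trajectories for quadratic differentials with an application to billiards*, Duke Math. J. 53 (1986).
- [MW] C. Matheus, G. Weitze-Schmithüsen, *Explicit Teichmüller curves with complementary series*, Bull. Soc. Math. France 141 (2013).
- [Ra] M. Ratner, *The rate of mixing for geodesic and horocycle flows*, Ergodic Theory Dynam. Systems 7 (1987).
- [SV] A. Salehi Golsefidy, P. Varjú, *Expansion in perfect groups*, Geom. Funct. Anal. 22 (2012).
- [Ve] W. Veech, *Siegel measures*, Ann. of Math. 148 (1998).
- [Vo] Ya. Vorobets, *Periodic geodesics on generic translation surfaces*, Contemp. Math. 385 (2005).
- [Wr] A. Wright, *Cylinder deformations in orbit closures of translation surfaces*, Geom. Topol. 19 (2015).
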